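\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\mathrm d}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sW}{\mathsf W}
\newcommand{\bu}{\mathbf u}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
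\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}

\title{A refined dispersion relation and\\ cellular instability of the Sedov--Taylor blast wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Sedov--Taylor blast wave is unstable when the adiabatic exponent $\gamma$ is close to one, as predicted by Vishniac in 1983. The shocked gas then forms a thin layer, for which the front plays the part of a duct of large cross-section, and we use a refined long-wave analysis resembling that by which Zumbrun obtained cellular instabilities of viscous shocks in such ducts. In dimensions two and three this gives a cascade of growing oscillatory modes, with angular degrees up to order $(\gamma-1)^{-1}$. In dimension two, that is, for the line explosion, we prove nonlinear instability. There are exact single-shock solutions of the Euler equations that start arbitrarily close to the blast wave, carry the same energy, and develop corrugations of a fixed relative size. Traced back to time zero, they all issue from the same release of energy at a point.
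\end{abstract}

\section{Introduction}

The self-similar flow of Sedov, Taylor and von Neumann \cite{Se,T,vN} is the standard description of a strong explosion, and its use presupposes that departures from symmetry die out. Vishniac \cite{V} predicted from a thin-shell model that in a sufficiently compressible gas they do not: the front should carry oscillating ripples that grow like a power of time. Ryu and Vishniac \cite{RV} solved the linearized equations numerically and placed the threshold near $\gamma=1.2$. Such ripples have been reported in laser experiments \cite{G+} and in simulations \cite{MN}, and the linear problem has been revisited in \cite{KWS,SBMM}.

These analyses are formal or numerical. We know of no proof that the blast wave has a growing mode for any $\gamma>1$, and of no nonlinear instability theorem for it. The density vanishes and the sound speed is infinite at the center, which puts the solution outside Majda's theory of shock fronts \cite{M}. The recent rigorous work \cite{Ci,CRS,CCSV} on self-similar compressible flow concerns implosions and their radial continuation.

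Here we prove spectral instability in dimensions two and three, and nonlinear instability in dimension two, for all $\gamma>1$ close enough to $1$. The linear analysis has a parallel in Zumbrun's study \cite{Z} of viscous shocks in a duct. There a branch of roots of the Evans function is expanded for long transverse waves. The first-order term is neutral, the second-order or \emph{refined} term of \cite{ZS} decides the outcome, and a wide duct samples the branch at many wave numbers, producing a cascade of cellular instabilities. In our problem the shocked layer has relative thickness of order $\gamma-1$, so the front is a duct about $(\gamma-1)^{-1}$ layers wide. The leading term of the expansion is Vishniac's relation. At that order the modes are neutral in space, in that they neither grow nor decay toward the center. The refined term shows that they decay, and this is what makes a nonlinear construction possible.

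\subsection{Equations and assumptions}

Consider the Euler equations of an ideal gas in $\RR^n$,
\begin{equation}\label{euler}
\begin{gathered}
\rho_t+\dv(\rho\bu)=0,\qquad (\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla p=0,\\
e_t+\dv((e+p)\bu)=0,\qquad e=\tfrac12\rho|\bu|^2+p/(\gamma-1),
\end{gathered}
\end{equation}
with the data of a point explosion,
\begin{equation}\label{data}
\rho=1,\qquad \rho\bu=0,\qquad e=E\delta_0\qquad\text{at }t=0.
\end{equation}
Set
\[
\eps=\frac{\gamma-1}{\gamma+1},\qquad w_\infty=\frac{\gamma-1}{\gamma},\qquad \nu=\frac{n+2}{2}.
\]
The blast wave has its front at $r=R(t)=R_1t^{1/\nu}$, with $R_1$ determined by $E$. We use the variables $\tau=\log R$, $\xi=\log(r/R)$, $\theta\in S^{n-1}$, and the unknowns $\sW=(\sU,\sV,\sP,\sS)$ defined by
\[
\bu=\frac{\dot R}{R}\,r\,(\sU e_r+\sV),\qquad p=\dot R^2e^{\sP},\qquad p\rho^{-\gamma}=\dot R^2e^{\sS},
\]
with $\sV$ tangent to the sphere. Let $D=\partial_\tau+(\sU-1)\partial_\xi+\sV\cdot\nabla_\theta$ and $\Theta=\exp(w_\infty\sP+\sS/\gamma-2\xi)$. Behind the front, \eqref{euler} becomes
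\begin{equation}\label{sim}
\begin{aligned}
&D\sU+\sU^2-|\sV|^2-\nu\sU+\Theta\sP_\xi=0, &\quad& D\sV+(2\sU-\nu)\sV+\Theta\nabla_\theta\sP=0,\\
&D\sP-n+\gamma(\sU_\xi+n\sU+\dv_\theta\sV)=0, && D\sS=n.
\end{aligned}
\end{equation}
On a shock $\xi=\eta(\tau,\theta)$ running into the cold gas $(\rho,\bu,p)=(1,0,0)$, the Rankine--Hugoniot conditions are
\begin{equation}\label{RH}
\begin{aligned}
&\sU=\frac{(1-\eps)(1+\eta_\tau)}{1+|\nabla_\theta\eta|^2}, &\quad& \sV=-\sU\nabla_\theta\eta,\\
&\sP=2\eta+\log\frac{(1-\eps)(1+\eta_\tau)^2}{1+|\nabla_\theta\eta|^2}, && \sS=\sP+\gamma\log\eps .
\end{aligned}
\end{equation}

The blast wave is the steady solution $\eta=0$, $\bar\sW(\xi)=(1-w,0,\bar\sP,\bar\sS)$ that satisfies Sedov's energy integral (\cite{Se}; \cite[\S106]{LL}),
\begin{equation}\label{integral}
h:=\frac{w}{\bar\Theta}=\frac{2(w_\infty-w)}{w_\infty(1-w)^2}.
\end{equation}
Define the layer coordinate $x\ge0$ by $\xi=\bar\xi(x)$, $\bar\xi'=-w$, $\bar\xi(0)=0$. A prime always means $\partial_x$. The front is $x=0$, where $w=\eps$ and $h=1/(1-\eps)$, and the center is $x=\infty$. Put
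\[
g=\bar\Theta\bar\sP_\xi,\qquad \alpha=2(1-w)-\nu,\qquad n_1=n-(n-2)w .
\]
The steady equations and the definition of $h$ give
\begin{equation}\label{steady}
\begin{gathered}
g=w'+(1-w)\Big(\frac n2+w\Big),\qquad
\bar\sP'=-gh=-\gamma\Big(\frac{w'}{w}+n(w_\infty-w)\Big),\\
\bar\sS'=n,\qquad \frac{h'}{h}=\frac{w'}{w}-w_\infty\bar\sP'-\frac n\gamma-2w=gh-n_1 .
\end{gathered}
\end{equation}

Let $\sigma>0$ be a sufficiently small absolute constant. The following assumptions concern the gas and an integer angular degree $l$.

\medskip
\quad (H0)\quad $n\in\{2,3\}$ and $0<\eps\le\sigma$.

\smallskip
\quad (H1)\quad $\eps l+l^{-1/2}\le\sigma$.

\smallskip
\quad (H2)\quad $\eps^{-1}l^{-3/2}\le\sigma$.

\medskip\noindent
For small $\eps$, (H1) and (H2) both hold throughout a range $C\eps^{-2/3}\le l\le c\eps^{-1}$. In Section 1 all constants are absolute unless stated otherwise.

\begin{lemma}\label{profile}
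Assume (H0), and let $\omega(x)=2/(1+e^{-nx})$. Uniformly in $x\ge0$,
\[
w=\eps\big(\omega+O(\eps)\big),\qquad h=2-\omega+O(\eps),\qquad g=\tfrac n2+O(\eps),
\]
\[
0<w_\infty-w\le C\eps h,\qquad 0<w'\le C\eps h,\qquad 0<h\le2,\qquad -C\le h'/h\le-\tfrac34 .
\]
The profile $\bar\sW$ is analytic in $\xi$ and continues analytically across $\xi=0$.
\end{lemma}

\begin{proof}
Eliminating $g$ from \eqref{steady} and using \eqref{integral},
\[
w'=\frac{wh(1-w)}{\gamma-wh}\Big(\frac n2+w-\frac n2(\gamma-1)(1-w)\Big).
\]
Thus $\varphi=1-w/w_\infty$ solves $\varphi'=-\varphi H(\varphi,\eps)$, $\varphi(0)=(1-\eps)/2$, where $H$ is analytic near $[0,\frac12]\times\{0\}$ and $H(\varphi,0)=n(1-\varphi)$. Hence $\varphi$ decays exponentially, uniformly in $\eps$. Gronwall's inequality applied to $\log\varphi$ gives $\varphi=(1+e^{nx})^{-1}+O(\eps)$. The claims follow from $h=2\varphi/(1-w)^2$ and \eqref{steady}.
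\end{proof}

In particular, $\bar\sP$ is bounded and the density tends to zero at the center.

\subsection{Spectral instability}

Let $Y$ be a spherical harmonic of degree $l$, so that $-\Delta_\theta Y=LY$ with $L=l(l+n-2)$. Perturb $\bar\sW$ by $e^{\lambda\tau}(UY,V\nabla_\theta Y,qY,SY)$ and the front by $e^{\lambda\tau}\eta Y$. With $D_\lambda=\lambda+\partial_x$ and $\vartheta=w_\infty q+S/\gamma$, the linearization of \eqref{sim} is
\begin{equation}\label{lin}
\begin{aligned}
&D_\lambda U+(\alpha+w'/w)U-q'/h+g\vartheta=0,\\
&D_\lambda V+\alpha V+wq/h=0,\\
&D_\lambda q+ghU/w+\gamma(nU-U'/w-LV)=0,\\
&D_\lambda S-nU/w=0.
\end{aligned}
\end{equation}
The linearization of \eqref{RH} is
\begin{equation}\label{linBC}
(U,V,q,S)=\eta\Big((1-\eps)\lambda-\frac{w'}w,\ \eps-1,\ 2\lambda+2-\frac{gh}w,\ 2\lambda+2+\frac nw\Big)
\quad\text{at }x=0.
\end{equation}
Since $wh<\gamma$, system \eqref{lin} can be solved for the derivatives. In the unknowns $(U,V,S,q/h)$ its coefficients are bounded and converge exponentially as $x\to\infty$.

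\begin{definition}
An \emph{unstable mode} is a solution of \eqref{lin}--\eqref{linBC} with $\eta\ne0$, $\re\lambda>0$ and $(U,V,S,q/h)=O(e^{x/2})$. It is \emph{regular} if $(U,V,S,q/h)$ decays exponentially in $x$, that is, like a positive power of $r/R$.
\end{definition}

An unstable mode has finite kinetic energy, and its pressure perturbation vanishes at the center, which is the condition imposed in \cite{RV}. Relative to the blast wave it grows like $t^{\lambda/\nu}$.

\begin{theorem}\label{t:lin}
Under (H0)--(H1) there is an unstable mode of degree $l$, with exponent
\begin{equation}\label{lambda}
\lambda_l=e^{i\pi/4}\Big(\frac n2\Big)^{1/2}L^{1/4}\Big(1+O\big(\eps^2l^2+l^{-1/2}\big)\Big).
\end{equation}
If (H2) also holds, this mode is regular.
\end{theorem}

\begin{remark}
As $\gamma\downarrow1$, at least $c(\gamma-1)^{-1}$ degrees therefore carry regular unstable modes. The growth exponents and frequencies increase like $l^{1/2}$, up to order $(\gamma-1)^{-1/2}$.
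\end{remark}

\subsection{Nonlinear instability}

For $n=2$ we regard $\theta$ as an angle. The blast wave is then also the solution of the three-dimensional equations that describes an explosion along a line.

\begin{theorem}\label{t:main}
Let $n=2$ and $E>0$, and let (H0)--(H2) hold with $l=m$. There are a positive multiple $k$ of $m$, a number $s\in\CC$ with $\re s\ge\re\lambda_m>0$, and constants $\delta,C>0$ depending on $\eps$ and $m$, with the following property. For every $z\in\CC$ there is a weak solution of \eqref{euler}--\eqref{data}, defined as long as
\[
A(t):=|z|R(t)^{\re s}\le\delta,
\]
such that:
\begin{enumerate}
\item[(i)] The gas is undisturbed outside a single compressive shock $r=R(t)e^{\eta}$. The function $\eta$ is real analytic and $2\pi/k$-periodic in $\theta$, and
\begin{equation}\label{front}
\big|\eta-2\re\big(zR^se^{ik\theta}\big)\big|\le CA^2,\qquad |\eta_\tau|+|\eta_\theta|\le CA .
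\end{equation}
\item[(ii)] Behind the shock the solution is $C^1$ for $r>0$, up to the front, and uniformly down to $r=0$,
\[
|\sW-\bar\sW|+|\nabla_{\tau,\xi,\theta}(\sW-\bar\sW)|\le CA .
\]
\item[(iii)] The total energy equals $E$ at all times.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:main}
There is $\gamma_0>1$ such that the following hold for $n=2$ and $1<\gamma<\gamma_0$.
\begin{enumerate}
\item[(a)] The blast wave is nonlinearly unstable. For some $c_0>0$ there are solutions of energy $E$, arbitrarily close to it at $t=1$ in the norms of (i)--(ii), whose front at a later time satisfies $\max r\ge(1+c_0)\min r$.
\item[(b)] The explosion problem \eqref{euler}--\eqref{data} has, locally in time, a continuum of single-shock solutions that are not radially symmetric.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $m$ satisfying (H1)--(H2), and decrease $\delta$ so that $C\delta\le\frac12$. As $z\to0$ we have $A(1)\to0$. When $A(t)=\delta$, \eqref{front} gives $\max\eta-\min\eta\ge3\delta$. This proves (a). Different $z$ give different solutions, because $z$ is the limit of $(2\pi R^{s})^{-1}\int_0^{2\pi}\eta e^{-ik\theta}\dd\theta$ as $t\downarrow0$. This proves (b).
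\end{proof}

\begin{remark}
The fronts in (a) have $k$-fold symmetry about the origin, so they are not close to any circle. The instability is therefore not removed by changing the center, energy or starting time of the blast wave. The use of an unstable self-similar solution to produce nonuniqueness, as in (b), goes back to Jia--\v Sver\'ak \cite{JS} and Vishik \cite{Vi}; see also \cite{ABC}.
\end{remark}

\subsection{Radial vs.\ cellular modes}

The homogeneous problem is simplest in terms of the displacement $(u,v)$ of a particle and the pressure perturbation $\Pi$ that it experiences. Let $\cT=D_\lambda^2+\alpha D_\lambda$ and $S_0=h(0)(2\lambda+2+n)$, and consider
\begin{equation}\label{lag}
\begin{aligned}
u'&=w\big[nu-Lv+(h\Pi-S_0e^{-\lambda x})/\gamma\big],\\
\cT v&=gu-w\Pi,\\
\Pi'-n_1\Pi&=\cT u+g\big((n-2)u-Lv\big),
\end{aligned}
\end{equation}
\begin{equation}\label{lagBC}
u(0)=1,\qquad v(0)=0,\qquad v'(0)=-1,\qquad \Pi(0)=2\lambda+2-g(0)h(0).
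\end{equation}
In the unknowns $(u,\Pi-u',v,v')$ this is a regular first-order initial value problem, again because $wh<\gamma$.

\begin{lemma}\label{l:lag}
Let $(u,v,\Pi)$ solve \eqref{lag}--\eqref{lagBC}, and put $\hat u=u/w$. Then
\[
U=wD_\lambda\hat u,\qquad V=D_\lambda v,\qquad q=h(\Pi-g\hat u),\qquad S=S_0e^{-\lambda x}+n\hat u
\]
is the solution of \eqref{lin}--\eqref{linBC} with $\eta=h(0)$.
\end{lemma}

\begin{proof}
The fourth equation of \eqref{lin} is immediate, and the second is the second equation of \eqref{lag}. By \eqref{steady}, $(gh)'=\gamma((w'/w)'-nw')$. It follows that the left side of the third equation equals
\[
D_\lambda\big[h\Pi+\gamma(nu-u'/w-Lv)\big]=D_\lambda\big[S_0e^{-\lambda x}\big]=0 .
\]
For the first equation, $g'=w''+\alpha w'$ gives $D_\lambda U+(\alpha+w'/w)U=\cT u-g'\hat u$. From \eqref{steady} and the first equation of \eqref{lag},
\[
\vartheta=h\Pi-\hat u'-(h'/h)\hat u+(n-2)u-Lv .
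\]
Also $-q'/h=-(\Pi-g\hat u)'-(h'/h)(\Pi-g\hat u)$. Adding these terms and using $h'/h=gh-n_1$, we obtain the third equation of \eqref{lag}.

At $x=0$, \eqref{lag}, \eqref{lagBC} and \eqref{steady} give $u'=-hw'$. With $h+1/\eps=h/\eps$ there, \eqref{linBC} follows by substitution.
\end{proof}

The nonlinear construction requires the absence of rapidly growing radial modes. For $L=0$ the unknowns $V$ and $v$ play no role.

\begin{lemma}\label{l:radial}
Assume (H0), $n=2$ and $L=0$. There is an absolute constant $\lambda_0$ such that, for real $\lambda\ge\lambda_0$, every solution of \eqref{lin}--\eqref{linBC} with $\eta\ne0$ satisfies $\liminf_{x\to\infty}e^{-2w_\infty x}|S|>0$.
\end{lemma}

\begin{proof}
Put $B=h(\Pi-u')$. Here $\alpha=-2w$ and $n_1=2$, so \eqref{lag} reads
\begin{align*}
(\gamma-wh)u'&=w\big[2\gamma u+B-S_0e^{-\lambda x}\big],\\
B'&=h\big[gB+2(\lambda+1-w)u'+\lambda(\lambda-2w)u\big].
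\end{align*}
For large $\lambda$ we have $B(0)>0$ and $B(0)\ge S_0-C$. As long as $u>\frac12$, $u'>-1$ and $B>0$, the function $B$ increases, and hence
\[
B-S_0e^{-\lambda x}\ge S_0(1-e^{-\lambda x})-C.
\]
The right side is at least $-C$, and it is nonnegative for $x\ge1$. Thus $u'\ge-C\eps$ on $[0,1]$ and $u'\ge2wu$ on $[1,\infty)$, so the three inequalities persist for all $x$. Since $w_\infty-w$ is integrable, the claim follows from $S\ge2u/w$.
\end{proof}

\subsection{The refined dispersion relation and cellular modes}

\subsubsection{The long-wave expansion}

The transverse wave number, in units of the layer thickness, is $K=\eps L^{1/2}$. Set
\[
\chi=\frac{n^2L}{4\lambda^4},\qquad\Lambda=\eps\lambda^2 .
\]
Let $\chi$ range over the disc $|\chi+1|\le\frac12$, and let $\lambda=\lambda(\chi)$ be the branch with $|\arg\lambda-\frac\pi4|\le\frac\pi{24}$. Under (H1),
\[
\re\lambda\ge\tfrac12|\lambda|,\qquad|\lambda|\asymp l^{1/2},\qquad|\Lambda|\asymp K\asymp\eps l,\qquad\eps=O(|\lambda|^{-2}).
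\]
Write $\langle f\rangle=\int_0^\infty e^{-nx}f\,\dd x$ and $I=\langle\omega(2-\omega)\rangle$. Direct integration gives $\langle\omega^2\rangle=2/n$, so that
\begin{equation}\label{I}
2\langle\omega\rangle=I+2/n .
\end{equation}

\begin{proposition}\label{p:evans}
Under (H0)--(H1) there is an analytic function $\cE(\chi)$ on the disc, each zero of which gives an unstable mode with exponent $\lambda(\chi)$, and
\begin{equation}\label{evans}
\cE=(1+\chi)\Big(1-\frac In(1-\chi)\Lambda\Big)+O\big(K^2+l^{-1/2}\big).
\end{equation}
\end{proposition}

\begin{proof}
Introduce
\[
y=\frac{nLv}{2\lambda^2},\qquad j=\frac{D_\lambda y}{\lambda},\qquad N=\frac{\Pi-D_\lambda u}{\lambda^2}.
\]
Let $\cR$ stand for any linear combination of $u$, $N$, $y$ and $e^{-\lambda x}$ whose coefficients are continuous in $x$, analytic in $\chi$, and uniformly $O(|\lambda|^{-1})$. Substitute $\Pi=\lambda^2N+\lambda u+u'$ in \eqref{lag}, solve the first equation for $u'$, and apply Lemma \ref{profile}. The result is
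\begin{equation}\label{scaled}
\begin{aligned}
u'&=\Lambda\big(\omega(2-\omega)N-\tfrac2n\omega y+\cR\big), &\quad N'-nN&=u-y+\cR,\\
j'+(\lambda+\alpha)j&=\lambda\chi\big(u-\tfrac2n\Lambda\omega N+\cR\big), & y'+\lambda y&=\lambda j .
\end{aligned}
\end{equation}
The conditions \eqref{lagBC} become
\begin{equation}\label{scaledBC}
u(0)=1,\qquad y(0)=0,\qquad j(0)=-2\lambda\chi/n,
\end{equation}
together with $N(0)=N_*$, where $N_*$ is analytic in $\chi$ and $O(|\lambda|^{-1})$.

We first solve \eqref{scaled}--\eqref{scaledBC} without the condition on $N(0)$, in the norm $\|f\|=\int_0^\infty e^{-x/2}|f|\,\dd x$. Integrate the equations for $u,j,y$ from $0$ and the equation for $N$ from $\infty$. The resulting Volterra operators, including the factors $\lambda$, are uniformly bounded because $\re\lambda\ge|\lambda|/2$. For the same reason the term coming from $j(0)$ has norm $O(1)$. With the terms containing $\Lambda$ or $\cR$ deleted, the system is triangular in the order $u,j,y,N$. The deleted terms have norm $O(K+|\lambda|^{-1})$, so a Neumann series gives a solution that is analytic in $\chi$ and satisfies
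\[
\|(u,j,y,N)\|\le C,\qquad\|u-1\|\le CK .
\]
For fixed $\lambda$ its derivative also has finite norm, so the solution is $O(e^{x/2})$. Define $\cE=n(N_*-N(0))$. By Lemma \ref{l:lag}, a zero of $\cE$ gives an unstable mode.

To compute $\cE$, let $|\varphi|+|\varphi'|\le Ce^{x}$. Multiply the last two equations of \eqref{scaled} by $\lambda^{-1}\varphi e^{-nx}$ and integrate by parts. This gives
\begin{equation}\label{M1}
\langle\varphi y\rangle=\chi\big(\langle\varphi u\rangle-\tfrac2n\varphi(0)-\tfrac2n\Lambda\langle\varphi\omega N\rangle\big)+O(|\lambda|^{-1}).
\end{equation}
Next let $\varphi$ be bounded and continuous, and put $\Phi(x)=\int_0^x\varphi$. The equation for $N$ gives $\langle\varphi N\rangle=-\langle\Phi(u-y)\rangle+O(|\lambda|^{-1})$. Since $\Phi(0)=0$ and $\langle\Phi\rangle=\langle\varphi\rangle/n$, applying \eqref{M1} to $\Phi$ yields
\begin{equation}\label{M2}
\langle\varphi N\rangle=-\frac{1-\chi}{n}\langle\varphi\rangle+O(K+|\lambda|^{-1}).
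\end{equation}
Now $-N(0)=\langle u-y\rangle+O(|\lambda|^{-1})$, so \eqref{M1} with $\varphi=1$ gives
\[
\cE=(1-\chi)\,n\langle u\rangle+2\chi+2\chi\Lambda\langle\omega N\rangle+O(|\lambda|^{-1}).
\]
By \eqref{I}, \eqref{M1} and \eqref{M2}, up to errors $O(K+|\lambda|^{-1})$,
\[
2\langle\omega y\rangle=\chi\Big(I-\frac2n\Big),\quad
2\langle\omega N\rangle=-\frac{1-\chi}n\Big(I+\frac2n\Big),\quad
\langle\omega(2-\omega)N\rangle=-\frac{1-\chi}nI .
\]
Therefore
\[
n\langle u\rangle=1+\langle u'\rangle=1-\frac\Lambda n\Big(I-\frac{2\chi}n\Big)+O(K^2+|\lambda|^{-1}).
\]
Substitution in the formula for $\cE$ gives \eqref{evans}.
\end{proof}

The leading relation $\chi=-1$ is the large-$l$ form of the thin-shell relation of \cite{V,RV}. What we need from \eqref{evans} is that the term of order $K$ vanishes at that root.

\begin{corollary}\label{c:root}
Under (H0)--(H1) there is an unstable mode of degree $l$ whose exponent $\lambda_l$ satisfies \eqref{lambda}.
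\end{corollary}

\begin{proof}
By Rouch\'e's theorem, $\cE$ has exactly one zero in the disc. By \eqref{evans}, that zero satisfies $1+\chi=O(K^2+l^{-1/2})$.
\end{proof}

\subsubsection{Behavior at the center}

We use the following standard fact \cite[Lectures 3--4]{Co}.

\medskip
\quad (D)\quad Let $\mathbb A(x)$ be a continuous matrix function that converges, as $x\to\infty$, to a matrix with no imaginary eigenvalues and with $p$ eigenvalues in $\re\mu<0$. Then the bounded solutions of $Y'=\mathbb AY$ on $[0,\infty)$ form a space of dimension $p$ and decay exponentially. For bounded continuous $F$, the equation $Y'=\mathbb AY+F$ has a bounded solution depending linearly and boundedly on $F$.

\medskip
Write \eqref{lin} in the unknowns $(U,V,S,Q)$, with $Q=q/h$, and let $x\to\infty$. A solution of the limiting system proportional to $e^{\mu x}$ satisfies
\[
\begin{aligned}
&(\lambda+\mu+\alpha)U-(\mu-n_1)Q+gS/\gamma=0, &\quad&(\lambda+\mu+\alpha)V+wQ=0,\\
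&(n-\mu/w)U=LV, &&(\lambda+\mu)S=nU/w,
\end{aligned}
\]
where $w,g,\alpha,n_1$ take their values at $x=\infty$. The characteristic equation is therefore
\begin{equation}\label{char}
T\big[(\mu-n_1)(\mu-nw)-w^2L\big]=\frac{gnwL}{\gamma},\qquad T:=(\lambda+\mu)(\lambda+\mu+\alpha).
\end{equation}

\begin{lemma}\label{l:center}
Assume (H0)--(H2), and let $\lambda$ and $\tilde L$ satisfy
\begin{equation}\label{range}
|\arg\lambda|\le\arg\lambda_l,\qquad\re\lambda\ge\re\lambda_l,\qquad
l\le\tilde L^{1/2}\le2l\,\frac{\re\lambda}{\re\lambda_l}.
\end{equation}
Then \eqref{char}, with $\tilde L$ in place of $L$, has three roots in $\re\mu<0$ and one in $\re\mu>\frac12$.
\end{lemma}

\begin{proof}
Multiply the right side of \eqref{char} by $t\in[0,1]$, and suppose that $\mu=\mu_1+i\mu_2$ is a root with $0\le\mu_1\le\frac12$. Then $|T|\ge c|\lambda|^2$. Dividing by $T$ and taking real parts, we get
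\begin{equation}\label{real}
\mu_2^2+w^2\tilde L\Big(1+\frac{tgn}{\gamma}\re\frac1{wT}\Big)=(\mu_1-n_1)(\mu_1-nw)\le n^2w .
\end{equation}
Since $\tilde L/|\lambda|^2\le Cl$, this gives $\mu_2^2\le Cw(1+l)\le C$. Hence $1/T=\lambda^{-2}+O(|\lambda|^{-3})$. By \eqref{lambda} and \eqref{range},
\[
\re\lambda^{-2}=\frac{\cos(2\arg\lambda)}{|\lambda|^2}\ge-\frac{C(\eps^2l^2+l^{-1/2})}{l},
\]
and so
\[
\re\frac1{wT}\ge-C\big(\eps l+\eps^{-1}l^{-3/2}\big)\ge-2C\sigma .
\]
The left side of \eqref{real} is thus at least $w^2l^2/2$. This contradicts \eqref{real}, because $wl^2\ge1/\sigma$ by (H2).

So no root meets the strip $0\le\re\mu\le\frac12$, and we may count at $t=0$. The roots are then $-\lambda$, $-\lambda-\alpha$, and two real numbers with product $nn_1w-w^2\tilde L<0$.
\end{proof}

\begin{remark}\label{r:refined}
Letting $\eps\to0$ at fixed small $K$, \eqref{lambda} and \eqref{char} give
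\[
\eps\lambda_l^2=\tfrac n2iK+O(K^3),\qquad \mu=2iK-\tfrac8nK^2+O(K^3)
\]
for the root $\mu$ nearest the origin. As in \cite{Z}, the first-order term is neutral and the second-order term decides. An error $O(K^2)$ in $\eps\lambda_l^2$ would leave the sign of $\re\mu$ undetermined.
\end{remark}

\subsubsection{The cascade}

\begin{proof}[Proof of Theorem \ref{t:lin}]
The first assertion is Corollary \ref{c:root}. Under (H2), the pair $(\lambda_l,L)$ satisfies \eqref{range}. Apply (D) with the weights $1$ and $e^{-x/2}$. By Lemma \ref{l:center}, the exponentially decaying solutions of \eqref{lin} and those that are $O(e^{x/2})$ both form spaces of dimension three. These spaces coincide, so the mode is regular.
\end{proof}

\subsection{Discussion and open problems}

The results confirm Vishniac's prediction for the Euler equations themselves, but only near $\gamma=1$. We do not estimate $\gamma_0$, and we do not prove the stability that the computations of \cite{RV} indicate for $\gamma$ above about $1.2$.

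For $n=3$ our result is spectral only. The proof of Theorem \ref{t:main} imposes $m$-fold rotational symmetry, so that each angular degree generated by the nonlinearity is either zero or large enough for Lemma \ref{l:center}. A similar use of symmetry to control a flow near a point appears in \cite{EJ}. On the sphere, products of harmonics contain low degrees, and for these \eqref{char} can have a second root in the right half-plane. The response near the center is then not a small relative perturbation, and a nonlinear theory for the spherical explosion seems to need a separate treatment of the hot core.

Our solutions are constructed directly, without a well-posedness theory for data near the blast wave, and are followed only while the corrugation is small. Whether it then saturates, as the simulations \cite{MN} suggest, is open. It would also be interesting to know whether the exponents $\lambda_l$ cross the imaginary axis as $\gamma$ increases, and whether they then give Hopf bifurcations in the time $\tau$. That would complete the analogy with \cite{Z}.

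\section{Nonlinear instability analysis}

We build the solutions as convergent double power series in a growing mode and its conjugate. This is the method of Poincar\'e and Lyapunov for unstable manifolds; see \cite{CFL}. All frequencies that occur lie in a cone where $\re\lambda$ is comparable to $|\lambda|$. In that cone the linearized equations gain a full derivative, so the quasilinear problem can be solved by contraction.

From now on $n=2$, (H0)--(H2) hold with $l=m$, and constants may depend on $\eps$ and $m$. Define
\[
\cG=\Big\{(\lambda,k)\in\CC\times m\mathbb Z:\ |\im\lambda|\le\frac{|k|}m\im\lambda_m,\quad
\re\lambda\ge\max\Big(1,\frac{|k|}m\Big)\re\lambda_m\Big\}.
\]
On $\cG$ we have
\begin{equation}\label{cone}
\re\lambda\ge\tfrac12|\lambda|,\qquad|\im\lambda|\le C|k|,\qquad|k|\le C|\lambda|,\qquad\eps k^2\le\tfrac12|\lambda|^2 .
\end{equation}
The last inequality holds because $\eps m^2/(\re\lambda_m)^2$ is at most an absolute multiple of $\sigma$. If $k\ne0$, then $(\lambda,k^2)$ satisfies \eqref{range}, and $wk^2\ge1/\sigma\ge40$. If $k=0$, then $\lambda$ is real and $\lambda\ge\lambda_0$.

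\subsection{Solvability}

For perturbations proportional to $e^{\lambda\tau+ik\theta}$, we now let $V$ denote the angular component itself, which is $ik$ times the $V$ of \eqref{lin}. With $W=(U,V,q,S)$, the inhomogeneous problem is
\begin{equation}\label{res}
\begin{aligned}
&D_\lambda U+(\alpha+w'/w)U-q'/h+g\vartheta=F_1,\\
&D_\lambda V+\alpha V+ikwq/h=F_2,\\
&D_\lambda q+ghU/w+\gamma(2U-U'/w+ikV)=hF_3,\\
&D_\lambda S-2U/w=F_4,\\
&W(0)=\eta\mathbf B+G .
\end{aligned}
\end{equation}
Here $\mathbf B$ is the vector multiplying $\eta$ in \eqref{linBC}, with second entry $ik(\eps-1)$. The function $F$ is bounded and continuous, and $G\in\CC^4$. We seek $(W,\eta)$ with finite norm
\[
\|(W,\eta)\|_{\lambda,k}=|\lambda|\,\|W\|_\infty+\|(U,V,S)'\|_\infty+\|q'/h\|_\infty+|k|\,\|q/h\|_\infty+|\lambda|^2|\eta| .
\]
Call $(\lambda,k)\in\cG$ an \emph{eigenpair} if there is such a solution with $F=0$, $G=0$ and $\eta\ne0$. By Theorem \ref{t:lin}, $(\lambda_m,m)$ is an eigenpair. By Lemma \ref{l:radial}, there is none with $k=0$.

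\begin{lemma}\label{l:solve}
If $(\lambda,k)\in\cG$ is not an eigenpair, then \eqref{res} has a unique solution of finite norm, and it depends boundedly on $(F,G)$.
\end{lemma}

\begin{proof}
Let $k\ne0$, and use the unknowns $(U,V,S,q/h)$. By Lemma \ref{l:center} and (D), the initial values of the bounded solutions form an affine hyperplane. The boundary condition prescribes an affine line, which is transverse to this hyperplane because $(\lambda,k)$ is not an eigenpair. The derivatives are then bounded by the equations.

Let $k=0$, and use the unknowns $(U,V,q,S)$. The limiting homogeneous system is
\[
U'=2w_\infty U+\frac{w_\infty\lambda}\gamma q,\quad q'=0,\quad V'=-(\lambda-2w_\infty)V,\quad S'=-\lambda S+\frac{2U}{w_\infty}.
\]
Its exponents are $2w_\infty$, $0$, $2w_\infty-\lambda$ and $-\lambda$. The same argument applies with the weight $e^{-w_\infty x}$, and Lemma \ref{l:radial} supplies the transversality. We obtain a unique solution that is $O(e^{w_\infty x})$.

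The equations then give $q'=O(he^{w_\infty x})$, so $q$ is bounded. Next $U'=2w_\infty U+O(1)$, which together with $U=O(e^{w_\infty x})$ forces $U$ to be bounded. Finally $V$, $S$ and the remaining terms of the norm are bounded by the equations.
\end{proof}

\subsection{Linear estimates}

\begin{proposition}\label{p:est}
There are $\lambda_*$ and $C$ such that, for $(\lambda,k)\in\cG$ with $|\lambda|\ge\lambda_*$, every solution of \eqref{res} of finite norm satisfies
\begin{equation}\label{est}
\|(W,\eta)\|_{\lambda,k}\le C\big(\|F\|_\infty+|\lambda||G|\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $\cF=\|F\|_\infty+|\lambda||G|+\|W\|_\infty+|\lambda||\eta|$. It suffices to bound the left side of \eqref{est} by $C\cF$, since the last two terms of $\cF$ can be absorbed when $|\lambda|$ is large.

\medskip
\emph{Reduction to an acoustic system.} Set
\[
Z=U+\frac{ikwV}\lambda,\qquad Q=\frac qh,\qquad J=U'-ikwV,\qquad\beta=\frac{wh}{\gamma-wh}\asymp h .
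\]
The first equation of \eqref{res} gives $q'/h=\lambda Z+J+O(\cF)$. The third gives $J=\frac w\gamma(\lambda q+q')+2wU+O(h\cF)$. Combining them,
\begin{equation}\label{J}
J=\beta\lambda(Z+Q)+2wU+O(h\cF),\qquad q'/h=\lambda Z+J+O(\cF).
\end{equation}
The second equation gives $Z'=J+k^2w^2Q/\lambda+O(|k|\cF/|\lambda|)$. Also $Q'=q'/h+2Q-gq$ by \eqref{steady}. Hence
\begin{equation}\label{ZQ}
\begin{aligned}
Z'&=(\beta\lambda+2w)Z+\big(\beta\lambda+k^2w^2/\lambda\big)Q+O\big((h+|k|/|\lambda|)\cF\big),\\
Q'&=(1+\beta)\lambda Z+(\beta\lambda+2)Q+O(\cF).
\end{aligned}
\end{equation}
The boundary condition gives
\begin{equation}\label{ZQ0}
\begin{aligned}
Z(0)&=(1-\eps)\big(1+\eps k^2/\lambda^2\big)\lambda\eta+O(\cF/|\lambda|),\\
Q(0)&=2(1-\eps)\lambda\eta+O(\cF/|\lambda|).
\end{aligned}
\end{equation}
We claim that
\begin{equation}\label{claim}
|\lambda|^2|\eta|+|\lambda|\,\|(Z,q)\|_\infty+|k|\,\|Q\|_\infty\le C\cF .
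\end{equation}
Granting this, $D_\lambda V$ and $D_\lambda S$ are $O(\cF)$, while $V(0)$ and $S(0)$ are $O(\cF/|\lambda|)$. Since $\re\lambda\ge|\lambda|/2$, it follows that $|\lambda|\,\|(V,S)\|_\infty+\|(V,S)'\|_\infty\le C\cF$. The bounds on $U$, $U'$ and $q'/h$ then follow from the definitions of $Z$ and $J$ and from \eqref{J}. It remains to prove \eqref{claim}.

\medskip
\emph{The case $k\ne0$.} Let $\lambda_1=\re\lambda$, and define
\[
\kappa=|k|+|\lambda|\sqrt h,\qquad\cH=|\lambda||Z|^2+\frac{\kappa^2}{|\lambda|}|Q|^2,\qquad
\cQ=\re(Z\bar Q)+\frac{|Q|^2}{\lambda_1}.
\]
Then $|\cQ|\le C\cH/\kappa$. Differentiating by means of \eqref{ZQ}, and using $|\im\lambda|\le C|k|$, we find
\begin{align*}
\cQ'={}&\frac1{\lambda_1}\Big[\big|\lambda_1Z+(2+w)Q\big|^2+\Big(\frac{k^2w^2\lambda_1^2}{|\lambda|^2}-4w-w^2\Big)|Q|^2\Big]+\beta\lambda_1|Z+Q|^2\\
&+O\Big(h|Z||Q|+h|Q|^2+\frac{|k|}{|\lambda|}|Z||Q|\Big)+O\big(\cF\sqrt{\cH/|\lambda|}\big).
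\end{align*}
The coefficient of $|Q|^2$ inside the bracket is at least $k^2w^2/8$, because $\lambda_1\ge|\lambda|/2$ and $wk^2\ge40$. The first line is therefore at least $c\cH$. The first error term is $O(\cH/|\lambda|)$. By \eqref{ZQ0} and \eqref{cone} we also control the boundary value, and for large $|\lambda|$,
\begin{equation}\label{Qineq}
\cQ'\ge c\cH-C\cF^2/|\lambda|,\qquad\cQ(0)\ge c|\lambda\eta|^2-C\cF^2/|\lambda|^2 .
\end{equation}

Fix $x_0\ge0$ and a large constant $M$, and let
\[
\psi(x)=\big(M|k|+|\lambda|\sqrt h\big)\exp\Big(-\frac1M\Big|\int_{x_0}^x\kappa\Big|\Big).
\]
Then $|\psi'|\le C\kappa\psi/M$ with $C$ independent of $M$, so we may fix $M$ such that $|\psi'\cQ|\le\frac c2\psi\cH$. Moreover $\int_0^\infty\psi\le2M^2$ and $\psi(0)\le C|\lambda|$. Since $Z$ and $Q$ are bounded, $\psi\cQ\to0$ as $x\to\infty$. Integrating $(\psi\cQ)'$ and using \eqref{Qineq}, we obtain
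\begin{equation}\label{weighted}
\psi(0)|\lambda\eta|^2+\int_0^\infty\psi\cH\,\dd x\le C\cF^2/|\lambda| .
\end{equation}
Taking $x_0=0$ gives $|\lambda|^2|\eta|\le C\cF$.

For general $x_0$, put $\kappa_0=\kappa(x_0)$ and $X=(\lambda Z,\kappa_0Q)$. On the interval $[x_0,x_0+1/\kappa_0]$ we have $\kappa\asymp\psi\asymp\kappa_0$, so by \eqref{weighted} the mean of $|X|^2$ there is $O(\cF^2)$. On the same interval \eqref{ZQ} gives $|X'|\le C\kappa_0(|X|+\cF)$. Gronwall's inequality yields $|X(x_0)|\le C\cF$, which proves \eqref{claim}.

\medskip
\emph{The case $k=0$.} Now $\lambda>0$ and $Z=U$. Let $\beta_0=\beta/h\asymp1$ and $\Gamma=\gamma h/w$. The function $\Gamma$ is decreasing, with $\Gamma\asymp h$, $|\Gamma'|\le C\Gamma$ and $\sqrt\Gamma\ge4h$. From \eqref{J},
\begin{equation}\label{Uq}
\begin{aligned}
U'&=\beta_0\big[\lambda(hU+q)+2\gamma U\big]+O(h\cF),\\
q'&=\beta_0\lambda(\Gamma U+hq)+O(h\cF).
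\end{aligned}
\end{equation}
We decouple this system with a solution of the Riccati equation
\[
f'=\beta_0\big[\lambda(f^2-\Gamma)-2\gamma f\big]
\]
that satisfies, for a large constant $M$,
\begin{equation}\label{barriers}
\max\Big(\frac{2\gamma}\lambda,\ \frac{\sqrt\Gamma}2-\frac M\lambda\Big)\le f\le f_+:=\frac\gamma\lambda+\sqrt{\frac{\gamma^2}{\lambda^2}+\Gamma}.
\end{equation}
The region \eqref{barriers} is invariant as $x$ decreases. Indeed, on $f=f_+$ we have $f'=0>f_+'$, and on $f=2\gamma/\lambda$ we have $f'<0$. On $f=\frac12\sqrt\Gamma-M/\lambda>0$ we have
\[
f'\le-\tfrac34\beta_0\lambda\Gamma\le-\tfrac32\beta_0M\sqrt\Gamma<\tfrac12(\sqrt\Gamma)' .
\]
A solution on $[0,\infty)$ is obtained as a limit of solutions started on $f=f_+$ at points tending to infinity. By \eqref{barriers}, $c(\lambda^{-1}+\sqrt h)\le f\le C$.

The bounded function $q_*=q+fU$ satisfies $q_*'=\beta_0\lambda(h+f)q_*+O(h\cF)$. Integrate from infinity, using $h(x')\le C\sqrt{h(x)}\,f(x')$ for $x'\ge x$. This gives
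\[
|q_*|\le C\sqrt h\,\cF/\lambda .
\]
By \eqref{ZQ0}, $q_*(0)=(2+(1-\eps)f(0))\lambda\eta+O(\cF/\lambda)$. Hence $\lambda^2|\eta|+\lambda|U(0)|\le C\cF$.

The first equation of \eqref{Uq} now reads
\[
U'=\varsigma U+O(\sqrt h\,\cF),\qquad\varsigma=\beta_0\big[\lambda(h-f)+2\gamma\big].
\]
The two lower bounds in \eqref{barriers} give $\varsigma\le\beta_0\lambda h$ and $\varsigma\le C-2c\lambda\sqrt h$. Thus $\varsigma+c\lambda\sqrt h$ is nonpositive where $\lambda\sqrt h\ge C/c$, and it is $O(\lambda\sqrt h)$ elsewhere. Since $h'/h\le-\frac34$, its positive part has uniformly bounded integral. Consequently
\[
|U(x)|\le C|U(0)|+C\cF\int_0^x\exp\Big(-c\lambda\int_{x'}^x\sqrt h\Big)\sqrt{h(x')}\,\dd x'\le C\cF/\lambda .
\]
The same bound holds for $q=q_*-fU$, which proves \eqref{claim}.
\end{proof}

We now choose a mode whose harmonics cannot resonate. The device of taking a nearly maximal growth rate is as in \cite{Gr,Vi}.

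\begin{corollary}\label{c:nonres}
There is an eigenpair $(s,k)$ with $k>0$ such that, for all integers $a,b\ge0$ with $a+b\ge2$, problem \eqref{res} at
\[
(\lambda_{ab},k_{ab})=\big(as+b\bar s,\ (a-b)k\big)
\]
is uniquely solvable and satisfies \eqref{est} with a constant independent of $a$ and $b$.
\end{corollary}

\begin{proof}
The set of eigenpairs is nonempty, is bounded by Proposition \ref{p:est}, and is invariant under $(\lambda,k)\mapsto(\bar\lambda,-k)$. Choose an eigenpair $(s,k)$ with $k>0$ for which $\re s$ exceeds half the supremum of the real parts. For $a+b\ge2$, the pair $(\lambda_{ab},k_{ab})$ lies in $\cG$, and $\re\lambda_{ab}\ge2\re s$, so it is not an eigenpair. Lemma \ref{l:solve} gives solvability. Proposition \ref{p:est} gives a uniform bound for all but finitely many $(a,b)$, and Lemma \ref{l:solve} covers the rest.
\end{proof}

\subsection{Perturbation equations}

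Fix a smooth function $\phi(x)$ with $\phi(0)=1$ and $\phi=0$ for $x\ge1$. For small $\eta(\tau,\theta)$, the substitution
\[
\xi=\bar\xi(x)+\phi(x)\eta(\tau,\theta)
\]
maps $x\ge0$ diffeomorphically onto the region $\xi\le\eta$ behind the front. Using the continuation of $\bar\sW$ from Lemma \ref{profile}, write
\[
\sW(\tau,\xi,\theta)=\bar\sW(\xi)+W(\tau,x,\theta).
\]
This is a nonlinear form of Alinhac's good unknown \cite{Al}. Because $W=0$ solves \eqref{sim} for every $\eta$, the linear part of the interior equations does not contain $\eta$. Thus \eqref{sim}--\eqref{RH} take the form \eqref{res}, with $\lambda$ and $ik$ replaced by $\partial_\tau$ and $\partial_\theta$, and with
\[
F=F(x,\mathbf j),\qquad G=G(\eta,\eta_\tau,\eta_\theta),
\]
\[
\mathbf j=\big(W,\ (U,V,S)',\ (U,V,S)_\theta,\ q'/h,\ q_\theta/h,\ \eta,\ \eta_\tau,\ \eta_\theta\big).
\]

\begin{lemma}\label{l:nonlin}
The functions $F$ and $G$ are real for real arguments and vanish to second order at $0$. They are holomorphic and bounded on a fixed complex neighborhood of $0$, with $F$ continuous in $x$ and bounded uniformly for $x\ge0$.
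\end{lemma}

\begin{proof}
For $G$ this follows from \eqref{RH} and the analyticity of $\bar\sW$. For $0\le x\le1$ it follows from the analyticity of $\bar\sW$ and the chain rule. Indeed, $\partial_\xi=(\phi'\eta-w)^{-1}\partial_x$, and the derivatives at fixed $\xi$ are $\partial_\tau-\phi\eta_\tau\partial_\xi$ and $\partial_\theta-\phi\eta_\theta\partial_\xi$. For $x\ge1$ we have $\Theta=(w/h)e^{\vartheta}$, and explicitly
\begin{align*}
F_1&=UU'/w-VU_\theta-U^2+V^2-g(e^\vartheta-1-\vartheta)+(e^\vartheta-1)\,q'/h,\\
F_2&=UV'/w-VV_\theta-2UV-w(e^\vartheta-1)\,q_\theta/h,\\
F_3&=(U/w)\,q'/h-V\,q_\theta/h,\\
F_4&=US'/w-VS_\theta .
\end{align*}
The coefficients $w$, $1/w$ and $g$ are bounded, and the unbounded factor $1/h$ enters only through components of $\mathbf j$.
\end{proof}

\subsection{Proof of nonlinear instability}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $(s,k)$ be as in Corollary \ref{c:nonres}. Then $|\lambda_{ab}|\asymp a+b$ and $|k_{ab}|\le C|\lambda_{ab}|$. We work with formal series $\sum_{a,b\ge0}f_{ab}\zeta_1^a\zeta_2^b$, on which $\partial_\tau$ and $\partial_\theta$ act by multiplying $f_{ab}$ by $\lambda_{ab}$ and $ik_{ab}$. Define three spaces of such series:
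\begin{itemize}
\item $\mathcal A$, with bounded continuous coefficients $f_{ab}(x)$ and norm $\sum\|f_{ab}\|_\infty$;
\item $\mathcal B$, with constant coefficients and norm $\sum(1+a+b)|f_{ab}|$;
\item $\mathcal X$, of series $X=(W,\eta)$ without constant term, with norm $\sum\|X_{ab}\|_{\lambda_{ab},k_{ab}}$.
\end{itemize}
The first two are Banach algebras. If $X\in\mathcal X$, then each component of $\mathbf j$ belongs to $\mathcal A$, and $\eta,\eta_\tau,\eta_\theta$ belong to $\mathcal B$, all with norms at most $C\|X\|$.

Substitute these series into the Taylor expansions of $F$ and $G$. By Lemma \ref{l:nonlin} and Cauchy's estimates, this defines a map $\mathcal N$ from a ball in $\mathcal X$ to $\mathcal A^4\times\mathcal B^4$, with $\mathcal N(0)=0$ and
\[
\|\mathcal N(X)-\mathcal N(\tilde X)\|\le C\big(\|X\|+\|\tilde X\|\big)\|X-\tilde X\| .
\]
Only terms with $a+b\ge2$ occur in $\mathcal N(X)$. By Corollary \ref{c:nonres}, solving \eqref{res} term by term defines a bounded operator $\mathcal S$ from such series into $\mathcal X$.

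Let $X_*$ be the solution with $\eta=1$ belonging to the eigenpair $(s,k)$. For small $\delta>0$, the equation
\begin{equation}\label{fixed}
X=2\delta\big(X_*\zeta_1+\overline{X_*}\,\zeta_2\big)+\mathcal S\mathcal N(X)
\end{equation}
has a solution of norm $O(\delta)$, by the contraction principle. Its terms with $a+b\ge2$ have total norm $O(\delta^2)$. The iteration preserves the symmetry $X_{ba}=\overline{X_{ab}}$, so the solution has this symmetry.

Now set
\[
\zeta_1=\frac z{2\delta}\,e^{s\tau+ik\theta},\qquad\zeta_2=\overline{\zeta_1}.
\]
When $A(t)\le\delta$ we have $|\zeta_1|=A/(2\delta)\le\frac12$. The series and their first derivatives converge uniformly, and they define a real $C^1$ solution of \eqref{sim}--\eqref{RH}. The linear terms in \eqref{fixed} are $O(A)$ and contribute $2\re(zR^se^{ik\theta})$ to $\eta$. The remaining terms are $O(\delta^2|\zeta_1|^2)=O(A^2)$. This proves (i) and (ii).

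Finally, extend the solution by $(\rho,\bu,p)=(1,0,0)$ outside the front. It satisfies \eqref{euler} classically away from the front and from $r=0$, and it satisfies the jump conditions on the front, where the density rises from $1$ to $1/\eps$. By (ii) and Lemma \ref{profile}, $\rho$, $\bu$ and $p$ are locally bounded for $t>0$. The line $r=0$ has codimension two in space-time and is therefore removable. So we have a weak solution for $t>0$, and its total energy is constant.

As $t\downarrow0$ we have $A(t)\to0$, so by (i) and (ii) this constant is the energy $E$ of the blast wave. The energy is supported in a disc of radius $O(R)$, and the integrals of $|\rho-1|$ and $|\rho\bu|$ are $O(R^2)$ and $O(R^2\dot R)=O(R)$, respectively. Hence the data \eqref{data} are attained. This proves (iii) and the theorem.
\end{proof}

\begin{thebibliography}{SBMM}
\small

\bibitem[ABC]{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

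\bibitem[Al]{Al} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989), 173--230.

\bibitem[CFL]{CFL} X. Cabr\'e, E. Fontich and R. de la Llave, \emph{The parameterization method for invariant manifolds I}, Indiana Univ. Math. J. 52 (2003), 283--328.

\bibitem[CCSV]{CCSV} J. Chen, G. Cialdea, S. Shkoller and V. Vicol, \emph{A new class of Euler explosions}, arXiv:2606.18152.

\bibitem[Ci]{Ci} G. Cialdea, \emph{Nonlinear stability of the Guderley imploding shock wave in radial symmetry}, arXiv:2610.01690.

\bibitem[CRS]{CRS} S. Cicortas, I. Rodnianski and E. Sandine, \emph{Instability of self-similar implosions for the compressible Euler equations}, arXiv:2611.07762.

\bibitem[Co]{Co} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.

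\bibitem[EJ]{EJ} T. M. Elgindi and I.-J. Jeong, \emph{Symmetries and critical phenomena in fluids}, Comm. Pure Appl. Math. 73 (2020), 257--316.

\bibitem[Gr]{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem[G+]{G+} J. Grun et al., \emph{Instability of Taylor--Sedov blast waves propagating through a uniform gas}, Phys. Rev. Lett. 66 (1991), 2738--2741.

\bibitem[JS]{JS} H. Jia and V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015), 3734--3766.

\bibitem[KWS]{KWS} D. Kushnir, E. Waxman and D. Shvarts, \emph{The stability of decelerating shocks revisited}, Astrophys. J. 634 (2005), 407--418.

\bibitem[LL]{LL} L. D. Landau and E. M. Lifshitz, \emph{Fluid Mechanics}, 2nd ed., Pergamon, 1987.

\bibitem[MN]{MN} M.-M. Mac Low and M. L. Norman, \emph{Nonlinear growth of dynamical overstabilities in blast waves}, Astrophys. J. 407 (1993), 207--218.

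\bibitem[M]{M} A. Majda, \emph{The stability of multidimensional shock fronts} and \emph{The existence of multidimensional shock fronts}, Mem. Amer. Math. Soc. 275 and 281 (1983).

\bibitem[vN]{vN} J. von Neumann, \emph{The point source solution}, in Collected Works, Vol. VI, Pergamon, 1963.

\bibitem[RV]{RV} D. Ryu and E. T. Vishniac, \emph{The growth of linear perturbations of adiabatic shock waves}, Astrophys. J. 313 (1987), 820--841.

\bibitem[SBMM]{SBMM} J. Sanz, S. E. Bouquet, C. Michaut and J. Mini\`ere, \emph{The spectrum of the Sedov--Taylor point explosion linear stability}, Phys. Plasmas 23 (2016), 062114.

\bibitem[Se]{Se} L. I. Sedov, \emph{Similarity and Dimensional Methods in Mechanics}, Academic Press, 1959.

\bibitem[T]{T} G. I. Taylor, \emph{The formation of a blast wave by a very intense explosion. I}, Proc. Roy. Soc. London Ser. A 201 (1950), 159--174.

\bibitem[Vi]{Vi} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I}, arXiv:1805.09426.

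\bibitem[V]{V} E. T. Vishniac, \emph{The dynamic and gravitational instabilities of spherical shocks}, Astrophys. J. 274 (1983), 152--167.

\bibitem[Z]{Z} K. Zumbrun, \emph{The refined inviscid stability condition and cellular instability of viscous shock waves}, Phys. D 239 (2010), 1180--1187.

\bibitem[ZS]{ZS} K. Zumbrun and D. Serre, \emph{Viscous and inviscid stability of multidimensional planar shock fronts}, Indiana Univ. Math. J. 48 (1999), 937--992.

\end{thebibliography}

\end{document}
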